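\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cory}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\vn}{\varnothing}
\newcommand{\sss}[1]{\mathfrak{S}_{#1}}
\newcommand{\hsss}[1]{\hat{\mathfrak{S}}_{#1}}
\newcommand{\spn}[1]{\langle\!\langle#1\rangle\!\rangle}
\newcommand{\ip}[2]{\left(#1:#2\right)}
\newcommand{\ps}{\mathsf{p}}
\newcommand{\db}{\mathsf{d}}
\newcommand{\spr}{\circledast}
\newcommand{\ges}{\succcurlyeq}
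\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{The generalised Saxl conjecture for Weyl groups of classical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Gu and Osborne extended Saxl's conjecture to finite Coxeter groups. We prove the remaining cases of their conjecture: in types $B$ and $D$, the square of the sum of the characters in the cuspidal family contains every irreducible character. This comes from a sharper theorem, which finds all constituents of the square of an irreducible character labelled by a pair of staircases, and bounds their multiplicities from below. For the symmetric group of degree $n$, it says that the square of the staircase character contains $2^{-n}$ times the regular character. We also determine the odd characteristics in which the square of the staircase Specht module has every indecomposable projective module as a summand. The proof exchanges a pair of staircases for a single spin character, and so obtains a recursion which halves the staircases.
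\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Saxl's conjecture, recently proved by OpenAI \cite{oai1}, says that the square of the character of the symmetric group labelled by a staircase contains every irreducible character. Chen, Gu and Osborne \cite{cgo} proposed a version for all finite Coxeter groups, in which the staircase character is replaced with the sum of the characters in a particular Lusztig family, and they verified it for the exceptional and non-crystallographic types. In types $B$ (equivalently $C$) and $D$ the family concerned is the \emph{cuspidal family}, described in \S\ref{subsec:families}. We prove the conjecture in these two remaining types.

\begin{thm}\label{thm:cuspidal}
Let $W$ be the Weyl group of type $B_n$ with $n=k^2+k$ and $k\geq1$, or of type $D_n$ with $n=k^2$ and $k\geq2$. Let $\Sigma$ be the sum of the characters in the cuspidal family of $W$. Then every irreducible character $\chi$ of $W$ occurs in $\Sigma^2$, with multiplicity at least $2^{-n-1}\chi(1)$.
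\end{thm}

This rests on a theorem about the square of a single irreducible character. Write $\ka_r=(r,r-1,\dots,1)$ for the staircase, and $t_r=\frac12r(r+1)$ for its size. Let $\chi(\la)$ be the irreducible character of the symmetric group labelled by a partition $\la$, and $f^\la$ its degree. Let $\chi(\la,\mu)$ be the irreducible character of the Weyl group of type $B$ labelled by a bipartition $(\la,\mu)$. We write $\ip{\ }{\ }$ for the inner product of characters.

\begin{thm}\label{main}
Let $r\geq s\geq0$, let $n=t_r+t_s$, and let $(\la,\mu)$ be a bipartition of $n$. Then $\chi(\la,\mu)$ occurs in $\chi(\ka_r,\ka_s)^2$ if and only if $|\mu|=2j$ for an integer $0\leq j\leq t_s$. When this holds,
\[
\ip{\chi(\ka_r,\ka_s)^2}{\chi(\la,\mu)}\geq2^{-n}\binom{t_s}{j}f^\la f^\mu.
\]
\end{thm}

The central element $-1$ acts in $\chi(\la,\mu)$ as $(-1)^{|\mu|}$. So when $r=s$, the square contains every irreducible character which is trivial on the centre, and no square of an irreducible character can contain more. When $s=0$, we obtain a quantitative form of Saxl's conjecture.

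\begin{cory}\label{cor:typeA}
Let $n=t_r$. Then $\ip{\chi(\ka_r)^2}{\chi(\la)}\geq2^{-n}f^\la$ for every partition $\la$ of $n$.
\end{cory}

Our proof also keeps track of projective characters, and this gives a modular version. Let $\mathrm{S}^\la$ denote the Specht module labelled by $\la$.

\begin{thm}\label{thm:modular}
Let $r\geq1$ and $n=t_r$, and let $\mathbb F$ be a field of odd characteristic $p$. Then every indecomposable projective $\mathbb F\sss n$-module is a direct summand of $\mathrm S^{\ka_r}\otimes\mathrm S^{\ka_r}$ if and only if $p>2r-1$. When this holds, the projective cover of a simple module $D$ occurs at least $2^{-n}\dim D$ times.
\end{thm}

The idea behind these results comes from work of Fayers and McDowell \cite{fm}. They show that $\chi(\la)$ is proportional to an irreducible spin character on elements of odd order exactly when the $2$-quotient of $\la$ is a pair of staircases. They observe \cite[\S5.2]{fm} that for RoCK blocks this proportionality amounts to the identity
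\begin{equation}\label{eq:fm}
s_{\ka_a}s_{\ka_b}=P_{\ka_a+\ka_b}
\end{equation}
between Schur functions and Schur $P$-functions. Thus a pair of staircases can be exchanged for one spin character. We apply this exchange to tensor squares. Dealing out the parts of a staircase alternately produces two strict partitions, each of the form $\ka_a+\ka_b$. By \eqref{eq:fm}, the corresponding spin characters are proportional to induced characters, so Mackey's formula applies to their squares. Staircases of half the height appear, and the process can be repeated.

\subsection{Discussion of earlier work}

Saxl's conjecture was recorded by Pak, Panova and Vallejo \cite{ppv}, and was motivated by the study of the Steinberg square in \cite{hstz}. Its proof in \cite{oai1} builds on a construction of Ikenmeyer \cite{ik}, and detects each constituent by contracting explicit tensors. An exposition is given by Slonim \cite{sl2}, and non-triangular degrees are treated in \cite{oai2}. Our proof of Corollary~\ref{cor:typeA} is independent of this work. Three other lines of research are close to ours.

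\begin{itemize}
\item
Spin characters were first applied to Saxl's conjecture by Bessenrodt \cite{be18}, who obtained all double hooks as constituents. She starts from the fact \cite{bk} that $\chi(\ka_r)$ is proportional to the product of the basic spin character and the spin character labelled by $\ka_r$. We use the same fact, in the form $s_{\ka_r}=P_{\ka_r}$. Spin representations are also the main tool in \cite{cgo}, where the classical types are related to tensor product problems for symmetric groups.

\item
Luo and Sellke \cite{ls} cut a staircase into four staircases of half the height, and apply the semigroup property of Kronecker coefficients. That argument produces one constituent from each choice of constituents of the four smaller squares. Our recursion has the same shape, but it retains a multiple of the whole induced character.

\item
Lower bounds for the multiplicities in $\chi(\ka_r)^2$ are studied in \cite{bbs,pp}. For $\la=\ka_r$, Corollary~\ref{cor:typeA} gives the order of magnitude $\sqrt{n!}\,e^{-O(n)}$ predicted by Pak and Panova \cite{pp}. We do not claim this asymptotic consequence as new; see Slonim \cite{sl1} for an approach through character estimates. The point of Corollary~\ref{cor:typeA} is that a single explicit bound holds for all $r$ and all $\la$.
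\end{itemize}

The exponential factor in Corollary~\ref{cor:typeA} cannot be removed. If $\chi(\ka_r)^2$ contains $c$ times the regular character, then comparing degrees gives $c\leq(f^{\ka_r})^2/n!$. By the hook length formula this ratio is $(e^2/8)^{n+o(n)}$, where $e^2/8\approx0.92$.

The module $\mathrm S^{\ka_r}$ is projective exactly when $p=2$ or $p>2r-1$. Bessenrodt, Bowman and Sutton \cite{bbs} conjecture that for $p=2$ its square has every indecomposable projective module as a summand. Theorem~\ref{thm:modular} proves the analogous statement at every other prime for which $\mathrm S^{\ka_r}$ is projective. We do not prove their conjecture itself; see Remark~\ref{rmk:two}.

\subsection{Description of the cuspidal families}\label{subsec:families}

We recall the cuspidal families from \cite[\S\S4.5, 4.6, 8.1]{lu}. Put $h=k+1$ in type $B$ and $h=k$ in type $D$, so that $n=hk$. The cuspidal family consists of the characters whose symbols have rows of lengths $h$ and $k$ and contain each of $0,1,\dots,h+k-1$ exactly once.

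To express this with partitions, let $\square=(k^h)$ be the rectangle with $h$ rows. For $\la\subseteq\square$, let
\[
\la^c=(k-\la_h,\dots,k-\la_1)
\]
be its complement. If the first row of such a symbol is the set of beta-numbers of $\la$, then by \cite[I.(1.7)]{mac} the second row is the set of beta-numbers of the conjugate partition $(\la^c)'$.

\begin{defn}\label{def:sigma}
Define the following character of the Weyl group of type $B_n$:
\[
\Sigma_\square=\sum_{\la\subseteq\square}\chi\bigl(\la,(\la^c)'\bigr).
\]
\end{defn}

In type $B$ we have $\Sigma=\Sigma_\square$. In type $D$ the two rows of a symbol are unordered, and here they are never equal, so $\Sigma_\square$ restricts to $2\Sigma$.

\begin{eg}
The cuspidal family of $B_2$ is labelled by $(\vn,(2))$, $((1),(1))$ and $((1^2),\vn)$. The cuspidal family of $D_4$ is labelled by $\{(2^2),\vn\}$, $\{(2),(1^2)\}$ and $\{(2,1),(1)\}$, and these characters have degrees $2$, $6$ and $8$.
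\end{eg}

\subsection{Structure of the paper}

Notation and standard results are set out in \S\ref{sec:background}. In \S\ref{sec:first} we introduce a rescaled Kronecker product, which records products of spin characters. We use it in \S\ref{sec:squares} to prove Theorems~\ref{main} and~\ref{thm:modular}, assuming three identities for staircases. Theorem~\ref{thm:cuspidal} is deduced in \S\ref{sec:cuspidal}. The three identities are proved in \S\ref{sec:identities}, which depends only on \S\S\ref{sec:background}--\ref{sec:first}.

\section{Background}\label{sec:background}

Our general reference for symmetric functions is \cite{mac}. All coefficients are real.

\subsection{Partitions}

We write $|\la|$ for the size of a partition $\la$, $l(\la)$ for its number of non-zero parts, and $\la'$ for its conjugate. The dominance order is denoted $\unlhd$. The partition $\la+\mu$ has parts $\la_i+\mu_i$, and $\la\sqcup\mu$ is formed by collecting the parts of $\la$ and $\mu$ together. A partition is \emph{strict} if its non-zero parts are distinct. The letters $\al,\be,\ga$ always denote strict partitions.

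The hook lengths of $\ka_r$ take the values $1,3,\dots,2r-1$.

\subsection{Characters of the symmetric group}

Let $\Lambda$ be the ring of symmetric functions, with monomial functions $m_\la$, Schur functions $s_\la$ and power sums $\ps_\la$. The characteristic map sends a class function $\xi$ on $\sss n$ to
\[
\ch\xi=\sum_{|\nu|=n}z_\nu^{-1}\xi(\nu)\ps_\nu,
\]
where $z_\nu$ is the centraliser order of a permutation of cycle type $\nu$. Thus $\ch\chi(\la)=s_\la$. Induction from $\sss a\times\sss b$ corresponds to multiplication in $\Lambda$. Restriction corresponds to the coproduct $\Delta$, for which the $\ps_i$ are primitive; we write $\Delta f=\sum f_{(1)}\otimes f_{(2)}$. Twisting by the sign character corresponds to the automorphism $\omega$, with $\omega s_\la=s_{\la'}$ and $\omega\ps_i=(-1)^{i-1}\ps_i$.

The pointwise product of class functions corresponds to the \emph{Kronecker product} $*$, given by $\ps_\la*\ps_\mu=\delta_{\la\mu}z_\la\ps_\la$. In particular, the Kronecker product of homogeneous elements of different degrees is zero.

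Let $\epsilon\colon\Lambda\to\mathbb R$ be the ring homomorphism sending each $\ps_i$ to $1$. Then $\epsilon(\ch\xi)$ is the multiplicity of the trivial character in $\xi$.

\subsection{Characters of the Weyl group of type \texorpdfstring{$B$}{B}}

Let $W_n$ be the Weyl group of type $B_n$. Put $\Lambda_B=\Lambda\otimes\Lambda$, and write $f[X]=f\otimes1$ and $f[Y]=1\otimes f$. We identify $\Lambda$ with a subring of $\Lambda_B$ by $f\mapsto f[X]$, and abbreviate
\[
x=\ps_1[X],\qquad y=\ps_1[Y].
\]
The characteristic map for the groups $W_n$ \cite[Ch.~I, Appendix~B]{mac} sends $\chi(\la,\mu)$ to $s_\la[X]s_\mu[Y]$. Here $\chi(\la,\vn)$ is the inflation of $\chi(\la)$, and $\chi(\vn,\la)$ is its twist by the linear character that takes the product of the signs. The regular character of $W_n$ is sent to $(x+y)^n$.

As before, induction from $W_a\times W_b$ corresponds to multiplication, restriction corresponds to the coproduct, and we write $*$ for the operation corresponding to the pointwise product. Put $\ps_i^\pm=\ps_i[X]\pm\ps_i[Y]$. The monomials $\ps^+_\la\ps^-_\mu$ are multiples of the indicator functions of the conjugacy classes. Distinct monomials have Kronecker product zero, and
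\begin{equation}\label{eq:Bpower}
(\ps^+_\la\ps^-_\mu)*(\ps^+_\la\ps^-_\mu)=2^{l(\la)+l(\mu)}z_\la z_\mu\,\ps^+_\la\ps^-_\mu.
\end{equation}
For $f,g\in\Lambda$, the descriptions of $\chi(\la,\vn)$ and $\chi(\vn,\la)$ give
\begin{equation}\label{eq:XY}
f[X]*g[X]=f[Y]*g[Y]=(f*g)[X],\qquad f[X]*g[Y]=(f*g)[Y].
\end{equation}

Restriction respects pointwise products, and $(\xi{\uparrow})\,\psi=(\xi\cdot\psi{\downarrow}){\uparrow}$. So for $f,g,u\in\Lambda_B$ we have
\begin{gather}
\Delta(f*g)=\sum(f_{(1)}*g_{(1)})\otimes(f_{(2)}*g_{(2)}),\label{eq:res}\\
(fg)*u=\sum(f*u_{(1)})(g*u_{(2)}).\notag
\end{gather}
Using the second formula twice gives \emph{Mackey's formula}
\begin{equation}\label{eq:mackey}
(fg)*(uv)=\sum(f_{(1)}*u_{(1)})(f_{(2)}*v_{(1)})(g_{(1)}*u_{(2)})(g_{(2)}*v_{(2)}).
\end{equation}

\subsection{Spin characters and Schur \texorpdfstring{$P$}{P}-functions}

Let $\Gamma=\mathbb R[\ps_1,\ps_3,\ps_5,\dots]\subseteq\Lambda$. We need the following properties of the Schur $P$-functions; see \cite[III.8]{mac} or \cite{stem}.
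\begin{enumerate}[(P1)]
\item
The $P_\al$, for strict partitions $\al$, form a basis of $\Gamma$. The difference $P_\al-m_\al$ is a non-negative combination of those $m_\la$ with $\la\lhd\al$.
\item
We have $\Delta P_\al=\sum_{\be,\ga}c^\al_{\be\ga}P_\be\otimes P_\ga$, with all $c^\al_{\be\ga}\geq0$.
\end{enumerate}
Since $\Delta m_\la=\sum_{\mu\sqcup\nu=\la}m_\mu\otimes m_\nu$, these imply a third property.
\begin{enumerate}[(P1),resume]
\item
If $c^\al_{\be\ga}>0$, then $\be\sqcup\ga\unlhd\al$. In particular $\be_1\leq\al_1$ and $\ga_1\leq\al_1$.
\end{enumerate}

Let $\hsss n$ be one of Schur's double covers of $\sss n$. A strict partition $\al$ of $n$ labels one irreducible spin character $\langle\al\rangle$ if $n-l(\al)$ is even, and an associate pair $\langle\al\rangle_\pm$ otherwise. As in \cite{fm}, we write $\spn\al$ for $\langle\al\rangle$ in the first case and for $(\langle\al\rangle_++\langle\al\rangle_-)/\sqrt2$ in the second. The class functions $\spn\al$ are orthonormal. We use the following results of Schur; see \cite{hh,stem}.

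\begin{thm}\label{thm:schur}
Let $\al$ be a strict partition of $n$.
\begin{enumerate}[(i)]
\item
The function $\spn\al$ is real, and vanishes on elements whose cycle type has an even part. For each partition $\nu$ of $n$ into odd parts there is an element of $\hsss n$ of cycle type $\nu$, not depending on $\al$, at which the values $\spn\al(\nu)$ satisfy
\[
P_\al=2^{-l(\al)/2}\sum_\nu z_\nu^{-1}\,2^{l(\nu)/2}\,\spn\al(\nu)\,\ps_\nu.
\]
\item
An irreducible spin character labelled by $\al$ has degree
\[
2^{\lfloor(n-l(\al))/2\rfloor}\,\frac{n!}{\prod_i\al_i!}\prod_{i<j\leq l(\al)}\frac{\al_i-\al_j}{\al_i+\al_j}.
\]
\end{enumerate}
\end{thm}

\subsection{Projective characters}\label{subsec:proj}

From now on $p$ is either $0$ or an odd prime. If $p$ is prime, a \emph{projective character} means the ordinary character of the lift of a projective module in characteristic $p$. If $p=0$, every character counts as projective. Only Theorem~\ref{thm:modular} requires $p>0$.

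Irreducible characters of $p$-defect zero are projective. Projectivity is preserved by induction, and by multiplication by an arbitrary character. The characters of the indecomposable projective modules are linearly independent.

\begin{defn}
For $f,g\in\Lambda_B$, write $f\ges g$ if $f-g$ is a non-negative linear combination of products $(\ch\xi)[X]\,(\ch\psi)[Y]$, where $\xi$ and $\psi$ are projective characters of symmetric groups.
\end{defn}

When $p=0$, this compares the coefficients of each $s_\la[X]s_\mu[Y]$. For any $p$ we have $x\ges0$ and $y\ges0$, and a product of elements $\ges0$ is again $\ges0$. So inequalities can be multiplied: if $f\ges g\ges0$ and $u\ges v\ges0$, then $fu\ges gv$.

\section{First results on products of spin characters}\label{sec:first}

By Theorem~\ref{thm:schur}(i), the Kronecker product of two $P$-functions differs from the characteristic of a product of spin characters by a factor of $2$ for each cycle. We begin by removing this factor.

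\begin{defn}
Define $\db\colon\Lambda_B\to\Lambda_B$ by $\db(f)=\sum f_{(1)}f_{(2)}$. This is the ring automorphism which multiplies each $\ps_i[X]$ and each $\ps_i[Y]$ by $2$. The \emph{spin product} of $f,g\in\Lambda_B$ is
\[
f\spr g=\db^{-1}(f*g).
\]
\end{defn}

\begin{lemma}\label{lem:rules}
\leavevmode
\begin{enumerate}[(i)]
\item
Formulae \eqref{eq:XY} and \eqref{eq:mackey} remain true with $\spr$ in place of $*$.
\item
For $f,g\in\Lambda_B$ we have $f*g=\sum(f_{(1)}\spr g_{(1)})(f_{(2)}\spr g_{(2)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply the ring automorphism $\db^{-1}$ to both sides of each formula. For (ii), multiplying together the two tensor factors in \eqref{eq:res} gives
\[
\db(f*g)=\sum(f_{(1)}*g_{(1)})(f_{(2)}*g_{(2)}),
\]
and we apply $\db^{-1}$ again.
\end{proof}

Part (ii) is what allows us to pass from ordinary characters to spin characters. The next lemma identifies the terms that arise.

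\begin{lemma}\label{lem:spinprod}
Let $\al$ and $\be$ be strict partitions of $n$. Then
\[
P_\al\spr P_\be=2^{-(l(\al)+l(\be))/2}\ch\bigl(\spn\al\spn\be\bigr).
\]
Consequently $\epsilon(P_\al\spr P_\be)=2^{-l(\al)}\delta_{\al\be}$.
\end{lemma}

\begin{proof}
The kernel of $\hsss n\to\sss n$ acts trivially in a product of two spin characters, so $\spn\al\spn\be$ is a class function on $\sss n$. Theorem~\ref{thm:schur}(i) gives
\[
P_\al*P_\be=2^{-(l(\al)+l(\be))/2}\sum_\nu z_\nu^{-1}\,2^{l(\nu)}\,\spn\al(\nu)\spn\be(\nu)\,\ps_\nu,
\]
where $\nu$ runs over partitions of $n$ into odd parts. Applying $\db^{-1}$ deletes the factor $2^{l(\nu)}$. As $\spn\al$ vanishes on all other cycle types, the first claim follows. The second holds because the $\spn\al$ are real and orthonormal.
\end{proof}

Let $\mathcal C_r$ be the set of non-negative linear combinations of the products $P_\al[X]P_\be[Y]$ with $\al_1\leq r$ and $\be_1\leq r$. By (P2) and (P3), the coproduct of an element of $\mathcal C_r$ is a sum of tensors with both factors in $\mathcal C_r$.

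\begin{propn}\label{prop:positive}
Suppose $p=0$ or $p>2r-1$. If $f,g\in\mathcal C_r$, then $f\spr g\ges0$.
\end{propn}

\begin{proof}
First take strict partitions $\al,\be$ of the same integer $n$, with $\al_1,\be_1\leq r$. Suppose $p>0$. None of the integers $\al_i!$ or $\al_i+\al_j$ (for $i<j$) is divisible by $p$. So by Theorem~\ref{thm:schur}(ii), the spin characters labelled by $\al$ have $p$-defect zero. Their products with the spin characters labelled by $\be$ are therefore projective characters of $\hsss n$. These products factor through $\sss n$, and the kernel of $\hsss n\to\sss n$ has order prime to $p$, so they are projective characters of $\sss n$. This conclusion is trivial if $p=0$. In either case, Lemma~\ref{lem:spinprod} gives $P_\al\spr P_\be\ges0$.

For the general case, we may assume that each of $f$ and $g$ has the form $P_\al[X]P_\be[Y]$. Expand $f\spr g$ using Lemma~\ref{lem:rules}(i) and (P2). The result is a non-negative combination of products of terms $(P_\al\spr P_\be)[X]$ and $(P_\al\spr P_\be)[Y]$. By (P3), all the strict partitions occurring have largest part at most $r$, so the first paragraph applies to each term.
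\end{proof}

\section{Squares of staircase characters}\label{sec:squares}

Here we prove the following inequality, and then deduce Theorems~\ref{main} and~\ref{thm:modular} from it. For integers $i\geq j\geq0$, put
\[
R(i,j)=2^{-i-j}\,x^{i-j}(x^2+y^2)^j.
\]
Then $R(i,j)\ges0$, and $R(i,j)R(i',j')=R(i+i',j+j')$.

\begin{thm}\label{thm:inequality}
Let $r\geq s\geq0$, and suppose $p=0$ or $p>2r-1$. Let $A=s_{\ka_r}[X]s_{\ka_s}[Y]$. Then $A*A\ges R(t_r,t_s)$.
\end{thm}

We keep the assumption on $p$ until \S\ref{subsec:consequences}.

\subsection{Splitting staircases}

We use three identities. They are known, and we give short proofs and references in \S\ref{sec:identities}.

\begin{propn}\label{prop:identities}
For all $a,b\geq0$:
\begin{enumerate}[(i)]
\item $s_{\ka_a}=P_{\ka_a}$;
\item $\Delta P_{\ka_a}=\sum P_\be\otimes P_\ga$, summed over the $2^a$ ordered pairs $(\be,\ga)$ with $\be\sqcup\ga=\ka_a$;
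\item $P_{\ka_a}P_{\ka_b}=P_{\ka_a+\ka_b}$.
\end{enumerate}
\end{propn}

For $m\geq1$, let $\eta_m=(m,m-2,m-4,\dots)$, ending in $1$ or $2$. Set $\eta_0=\eta_{-1}=\vn$. For every $m\geq0$ we have
\begin{equation}\label{eq:eta}
\ka_m=\eta_m\sqcup\eta_{m-1},\qquad\eta_m=\ka_{\lceil m/2\rceil}+\ka_{\lfloor m/2\rfloor}.
\end{equation}
The recursion alternates between these two decompositions. We record one step of it as follows.

\begin{defn}
A \emph{splitting} of $m\geq0$ is a triple $(m_1,m_2,m_3)$ of integers $\geq-1$ such that
\[
\eta_{m_1}\sqcup\eta_{m_2}=\ka_{\lceil m/2\rceil},\qquad\eta_{m_2}\sqcup\eta_{m_3}=\ka_{\lfloor m/2\rfloor}.
\]
\end{defn}

By \eqref{eq:eta}, any splitting of $m$ satisfies
\begin{equation}\label{eq:sizes}
|\eta_m|=|\eta_{m_1}|+2|\eta_{m_2}|+|\eta_{m_3}|.
\end{equation}

\begin{lemma}\label{lem:splitting}
Let $a\geq b\geq0$. There are splittings $(a_1,a_2,a_3)$ of $a$ and $(b_1,b_2,b_3)$ of $b$ such that $\lceil a/2\rceil\geq a_i\geq b_i$ for each $i$.
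\end{lemma}

\begin{proof}
The following choices are splittings by \eqref{eq:eta}, and the inequalities can be read off.
\[
\begin{array}{ccccc}
a&b&\text{given that}&(a_1,a_2,a_3)&(b_1,b_2,b_3)\\\hline
2c+1&2d+1&d\leq c&(c+1,c,c-1)&(d+1,d,d-1)\\
2c+1&2d&d\leq c&(c+1,c,c-1)&(d-1,d,d-1)\\
2c&2d+1&d\leq c-1&(c,c-1,c)&(d+1,d,d-1)\\
2c&2d&d\leq c&(c,c-1,c)&(d,d-1,d)
\end{array}
\qedhere
\]
\end{proof}

\subsection{The recursion}

For $a,b\geq-1$, put $Z(a,b)=P_{\eta_a}[X]P_{\eta_b}[Y]$.

\begin{propn}\label{prop:recursion}
If $r\geq a\geq b\geq-1$, then $Z(a,b)\spr Z(a,b)\ges R(|\eta_a|,|\eta_b|)$.
\end{propn}

\begin{proof}
Since $\eta_{-1}=\eta_0$, we may assume $b\geq0$. We use induction on $a$.

If $a\leq1$, then $Z(a,b)$ is $1$, $x$ or $xy$. By \eqref{eq:XY} and \eqref{eq:mackey} we have $x*x=x$ and $(xy)*(xy)=x^2+y^2$. Hence
\[
1\spr1=1,\qquad x\spr x=\tfrac12x,\qquad(xy)\spr(xy)=\tfrac14(x^2+y^2),
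\]
and these are $R(0,0)$, $R(1,0)$ and $R(1,1)$.

Now suppose $a\geq2$. By \eqref{eq:eta} and Proposition~\ref{prop:identities}(iii), we have $Z(a,b)=fg$, where
\[
f=P_{\ka_{\lceil a/2\rceil}}[X]\,P_{\ka_{\lceil b/2\rceil}}[Y],\qquad g=P_{\ka_{\lfloor a/2\rfloor}}[X]\,P_{\ka_{\lfloor b/2\rfloor}}[Y].
\]
Choose splittings as in Lemma~\ref{lem:splitting}, and write $Z_i=Z(a_i,b_i)$. By Proposition~\ref{prop:identities}(ii), both $\Delta f$ and $\Delta g$ are sums of tensors with factors in $\mathcal C_r$. One term of $\Delta f$ is $Z_1\otimes Z_2$, and one term of $\Delta g$ is $Z_2\otimes Z_3$.

Expand $(fg)\spr(fg)$ by Mackey's formula, using Lemma~\ref{lem:rules}(i). Every term of the expansion is $\ges0$ by Proposition~\ref{prop:positive}. We keep only the term that takes $Z_1\otimes Z_2$ from both copies of $\Delta f$ and $Z_2\otimes Z_3$ from both copies of $\Delta g$. This gives
\[
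Z(a,b)\spr Z(a,b)\ges(Z_1\spr Z_1)\,(Z_2\spr Z_2)^2\,(Z_3\spr Z_3).
\]
We have $a>\lceil a/2\rceil\geq a_i\geq b_i$, so the inductive hypothesis applies to each factor. Multiplying the resulting inequalities and using \eqref{eq:sizes} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
By Proposition~\ref{prop:identities}(i) we have $A=P_{\ka_r}[X]P_{\ka_s}[Y]$. So by Proposition~\ref{prop:identities}(ii) and \eqref{eq:eta}, $\Delta A$ is a sum of tensors with factors in $\mathcal C_r$, one of which is $Z(r,s)\otimes Z(r-1,s-1)$. Expand $A*A$ using Lemma~\ref{lem:rules}(ii), and discard all but one term using Proposition~\ref{prop:positive}. Then Proposition~\ref{prop:recursion} gives
\begin{align*}
A*A&\ges\bigl(Z(r,s)\spr Z(r,s)\bigr)\bigl(Z(r-1,s-1)\spr Z(r-1,s-1)\bigr)\\
&\ges R(|\eta_r|,|\eta_s|)\,R(|\eta_{r-1}|,|\eta_{s-1}|)\\
&=R(t_r,t_s).\qedhere
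\end{align*}
\end{proof}

\begin{eg}
Take $r=3$, $s=0$ and $p=0$. We have $\ka_3=(3,1)\sqcup(2)$, with
\[
P_{(3,1)}=s_{(2,1)}s_{(1)}=\tfrac13(\ps_1^4-\ps_3\ps_1),\qquad P_{(2)}=\ps_1^2.
\]
A direct calculation gives $P_{(2)}\spr P_{(2)}=\frac12\ps_1^2$ and
\[
P_{(3,1)}\spr P_{(3,1)}=\tfrac16\ps_1^4+\tfrac1{12}\ps_3\ps_1=\tfrac14\bigl(s_{(4)}+2s_{(3,1)}+s_{(2^2)}+2s_{(2,1^2)}+s_{(1^4)}\bigr).
\]
The coefficients of these five Schur functions in $\ps_1^4$ are $1,3,2,3,1$. So the last expression is $\ges\frac18\ps_1^4$, and $s_{\ka_3}*s_{\ka_3}\ges\frac1{16}\ps_1^6$. The constant supplied by Theorem~\ref{thm:inequality} is $\frac1{64}$.
\end{eg}

\subsection{Constituents and projective summands}\label{subsec:consequences}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $p=0$, and let $A$ be as in Theorem~\ref{thm:inequality}. Apply \eqref{eq:mackey} with $f=u=s_{\ka_r}[X]$ and $g=v=s_{\ka_s}[Y]$, using homogeneous terms of the coproducts. In a non-zero term of the expansion, $f_{(2)}$, $u_{(2)}$, $g_{(1)}$ and $v_{(1)}$ all have the same degree $j$, and $j\leq t_s$. By \eqref{eq:XY}, such a term has degree $2j$ in $Y$. So the condition on $|\mu|$ is necessary.

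Conversely, Theorem~\ref{thm:inequality} gives
\[
A*A\ges2^{-n}\sum_{j=0}^{t_s}\binom{t_s}jx^{n-2j}y^{2j}.
\]
If $|\mu|=2j$, then the coefficient of $s_\la[X]s_\mu[Y]$ in $x^{n-2j}y^{2j}$ is $f^\la f^\mu$. This proves the lower bound, and hence sufficiency.
\end{proof}

Corollary~\ref{cor:typeA} is the case $s=0$.

\begin{proof}[Proof of Theorem~\ref{thm:modular}]
Write $S=\mathrm S^{\ka_r}$. Suppose $p>2r-1$. No hook length of $\ka_r$ is divisible by $p$, so $S$ is projective, and $S\otimes S$ is a projective module with character $\chi(\ka_r)^2$. By Theorem~\ref{thm:inequality} with $s=0$, subtracting $2^{-n}$ times the regular character from $\chi(\ka_r)^2$ leaves a non-negative combination of projective characters. Every field is a splitting field for $\sss n$, so the projective cover of a simple module $D$ occurs $\dim D$ times in the regular module. It therefore occurs at least $2^{-n}\dim D$ times in $S\otimes S$.

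Now suppose $p\leq2r-1$. Then $p$ is a hook length of $\ka_r$, so $p$ divides $n!/f^{\ka_r}$. Let $L$ be the Specht module over $\mathbb Z$ labelled by $\ka_r$, and put $N=\sum_{w\in\sss n}w$. For $\phi\in\End_{\mathbb Z}(L)$, Schur's lemma gives
\[
\sum_{w\in\sss n}w\phi w^{-1}=\frac{n!}{f^{\ka_r}}\tr(\phi)\,\mathrm{id}_L.
\]
So $N$ acts as zero on $\End_{\mathbb F}(S)$. But $N$ acts non-trivially on the projective cover of the trivial module, which is therefore not a summand of $\End_{\mathbb F}(S)$. Since $\ka_r$ is self-conjugate, we have $S^*\cong S\otimes\mathrm{sgn}$ by \cite[Theorem 8.15]{james}, and so $\End_{\mathbb F}(S)\cong S\otimes S\otimes\mathrm{sgn}$. Hence the projective cover of the sign module is not a summand of $S\otimes S$.
\end{proof}

\begin{rmk}\label{rmk:two}
The identities in Proposition~\ref{prop:identities} do not involve $p$. The step that fails for $p=2$ is Proposition~\ref{prop:positive}: a double cover has a central involution, so none of its characters has $2$-defect zero. The terms we discard then need not be non-negative combinations of projective characters, and so our argument does not reach the conjecture of \cite{bbs}.
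\end{rmk}

\section{Squares of cuspidal families}\label{sec:cuspidal}

In this section $p=0$. We prove Theorem~\ref{thm:cuspidal} by expressing $\Sigma_\square^2$ in terms of the square of a rectangle, and then cutting the rectangle into two staircases.

Define a ring homomorphism $\Psi\colon\Lambda\to\Lambda_B$ by
\[
\Psi(f)=\sum f_{(1)}[X]\,(\omega f_{(2)})[Y].
\]
It sends $\ps_i$ to $\ps_i^+$ if $i$ is odd, and to $\ps_i^-$ if $i$ is even. If $f\ges0$, then $\Psi(f)\ges0$. In representation-theoretic terms, $\Psi$ inflates a representation to $W_n$ and tensors it with the exterior algebra of the reflection representation.

For the rectangle $\square$ of \S\ref{subsec:families}, the Littlewood--Richardson rule gives
\begin{equation}\label{eq:rect}
\Delta s_\square=\sum_{\la\subseteq\square}s_\la\otimes s_{\la^c}.
\end{equation}
Comparing with Definition~\ref{def:sigma}, we see that $\ch\Sigma_\square=\Psi(s_\square)$. This is a form of the description of cuspidal families through spin representations in \cite{cgo}.

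\begin{lemma}\label{lem:psi}
For $f,g\in\Lambda$ we have
\[
\Psi(f)*\Psi(g)=\sum\Psi(f_{(1)}*g_{(1)})\,\Psi(f_{(2)}*g_{(2)}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:res}, the right-hand side is $\Psi(\db(f*g))$. By bilinearity we may take $f=\ps_\la$ and $g=\ps_\mu$. Now $\Psi(\ps_\la)=\ps^+_\sigma\ps^-_\tau$, where $\sigma$ consists of the odd parts of $\la$ and $\tau$ of the even parts. Since $z_\la=z_\sigma z_\tau$, formula \eqref{eq:Bpower} gives
\[
\Psi(\ps_\la)*\Psi(\ps_\mu)=\delta_{\la\mu}\,2^{l(\la)}z_\la\,\Psi(\ps_\la)=\Psi(\db(\ps_\la*\ps_\mu)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cuspidal}]
The complement of $\ka_k$ in $\square=(k^h)$ is $\ka_{h-1}$, both for $h=k$ and for $h=k+1$. Apply Lemma~\ref{lem:psi} with $f=g=s_\square$, and expand using \eqref{eq:rect}. Every term is $\ges0$, and we keep the one in which both coproducts contribute $s_{\ka_k}\otimes s_{\ka_{h-1}}$. By Corollary~\ref{cor:typeA},
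\[
\ch\Sigma_\square^2\ges\Psi(s_{\ka_k}*s_{\ka_k})\,\Psi(s_{\ka_{h-1}}*s_{\ka_{h-1}})\ges2^{-n}\Psi(\ps_1)^n=2^{-n}(x+y)^n.
\]
So $\Sigma_\square^2$ contains $2^{-n}$ times the regular character of $W_n$. This proves the theorem in type $B$.

In type $D$, the subgroup $W$ has index $2$ in $W_n$. The character $\Sigma_\square^2$ restricts to $4\Sigma^2$, and the regular character of $W_n$ restricts to twice that of $W$. So $\Sigma^2$ contains $2^{-n-1}$ times the regular character of $W$.
\end{proof}

\begin{eg}
In type $B_2$ we have $\square=(1^2)$. By Lemma~\ref{lem:psi}, $\ch\Sigma^2=\Psi(2s_{(2)}+\ps_1^2)$. That is,
\[
\Sigma^2=3\chi((2),\vn)+\chi((1^2),\vn)+4\chi((1),(1))+\chi(\vn,(2))+3\chi(\vn,(1^2)).
\]
\end{eg}

\begin{rmk}
If one asks only that every $\chi$ should occur in $\Sigma^2$, then the argument of this section can take the theorem of \cite{oai1} as its input in place of Corollary~\ref{cor:typeA}. The multiplicity bound needs \S\ref{sec:squares}, as does the next corollary.
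\end{rmk}

For the characters which are trivial on the centre, one member of the family often suffices.

\begin{cory}
Let $W$ be as in Theorem~\ref{thm:cuspidal}, with $k$ even in type $D$. Let $\xi$ be the irreducible character of $W$ labelled by $(\ka_k,\ka_k)$ in type $B$, or by $\{\ka_k,\ka_{k-1}\}$ in type $D$. Then the constituents of $\xi^2$ are precisely the irreducible characters of $W/\{\pm1\}$.
\end{cory}

\begin{proof}
In both cases $n$ is even, so $-1$ is a central element of $W$, and it acts trivially in $\xi^2$. In type $B$ the result is the case $r=s=k$ of Theorem~\ref{main}.

In type $D$, an irreducible character of $W/\{\pm1\}$ occurs in the restriction of some $\chi(\la,\mu)$ with $|\mu|$ even. Since $\chi(\la,\mu)$ and $\chi(\mu,\la)$ have the same restriction, we may assume $|\mu|\leq\frac12k^2$. As $k\geq2$, we have $\frac12k^2\leq k^2-k=2t_{k-1}$. So $\chi(\la,\mu)$ occurs in $\chi(\ka_k,\ka_{k-1})^2$ by Theorem~\ref{main}, and we restrict to $W$.
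\end{proof}

\section{Staircase identities}\label{sec:identities}

It remains to prove Proposition~\ref{prop:identities}. Parts (i) and (ii) are classical; see \cite[III.8]{mac} and \cite{worley}. Together with (i), part (iii) is the identity \eqref{eq:fm} from \cite{fm}, and it also appears in earlier work on products of $P$-functions and on skew staircases \cite{be02,dewitt}. To prove (ii) and (iii), we find some of the terms and then use Lemma~\ref{lem:spinprod} to show that there is no room for any others.

\begin{proof}[Proof of Proposition~\ref{prop:identities}(i)]
Every hook length of $\ka_a$ is odd, so the Murnaghan--Nakayama rule gives $s_{\ka_a}\in\Gamma$. Write $s_{\ka_a}=\sum d_\al P_\al$. If $\al$ is maximal in the dominance order subject to $d_\al\neq0$, then $m_\al$ occurs in $s_{\ka_a}$ by (P1), and so $\al\unlhd\ka_a$. Hence every $\al$ with $d_\al\neq0$ satisfies $\al\unlhd\ka_a$.

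Suppose some such $\al$ differs from $\ka_a$. At the first index $i$ where they differ, we have $\al_i<(\ka_a)_i$. As $\al$ is strict, it follows that $\al_j\leq(\ka_a)_j$ for all $j>i$, so $|\al|<t_a$. This is a contradiction. Thus $s_{\ka_a}$ is a multiple of $P_{\ka_a}$, and the coefficient of $m_{\ka_a}$ is $1$ in both.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:identities}(ii)]
Abbreviate $c^{\ka_a}_{\be\ga}$ to $c_{\be\ga}$, and suppose $\be\sqcup\ga=\ka_a$. The coefficient of $m_\be\otimes m_\ga$ in $\Delta P_{\ka_a}$ is $1$. If a term $c_{\tilde\be\tilde\ga}P_{\tilde\be}\otimes P_{\tilde\ga}$ contributes to this coefficient, then (P1) and (P3) give
\[
\be\unlhd\tilde\be,\qquad\ga\unlhd\tilde\ga,\qquad\tilde\be\sqcup\tilde\ga\unlhd\be\sqcup\ga.
\]
The sum of the squares of the parts is strictly increasing in the dominance order and is additive under $\sqcup$. This forces $\tilde\be=\be$ and $\tilde\ga=\ga$, and so $c_{\be\ga}=1$.

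Now apply $\epsilon$ to Lemma~\ref{lem:rules}(ii), with $f=g=s_{\ka_a}=P_{\ka_a}$. The trivial character occurs once in $\chi(\ka_a)^2$, so Lemma~\ref{lem:spinprod} gives
\[
1=\sum_{\be,\ga}c_{\be\ga}^2\,2^{-l(\be)-l(\ga)}.
\]
Each of the $2^a$ pairs with $\be\sqcup\ga=\ka_a$ contributes $2^{-a}$. All other coefficients are therefore zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:identities}(iii)]
We may assume $a\geq b$. Write $F=P_{\ka_a}P_{\ka_b}=\sum d_\al P_\al$. By (P1), $F$ is $m_{\ka_a+\ka_b}$ plus a combination of less dominant monomial functions, and so $d_{\ka_a+\ka_b}=1$. By Lemma~\ref{lem:spinprod},
\begin{equation}\label{eq:norm}
\epsilon(F\spr F)=\sum_\al d_\al^2\,2^{-l(\al)}.
\end{equation}

We can also compute $\epsilon(F\spr F)$ from Mackey's formula, taking $f=u=P_{\ka_a}$ and $g=v=P_{\ka_b}$ and expanding the coproducts by (ii). By Lemma~\ref{lem:spinprod}, a term survives only when the two entries in each of the four brackets of \eqref{eq:mackey} agree. This happens exactly when $f_{(2)}$, $u_{(2)}$, $g_{(1)}$ and $v_{(1)}$ all equal one $P_\be$, where the parts of $\be$ form a subset of $\{1,\dots,b\}$. There are $2^b$ choices of $\be$, and each contributes
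\[
2^{-(a-l(\be))}\cdot2^{-l(\be)}\cdot2^{-l(\be)}\cdot2^{-(b-l(\be))}=2^{-a-b}.
\]
So $\epsilon(F\spr F)=2^{-a}$. Since $l(\ka_a+\ka_b)=a$, the term $\al=\ka_a+\ka_b$ accounts for the whole of \eqref{eq:norm}, and every other $d_\al$ is zero.
\end{proof}

With these identities in place, the proofs of Theorems~\ref{thm:cuspidal}, \ref{main} and~\ref{thm:modular} are complete.

\begin{thebibliography}{99}

\bibitem{be02}
C.~Bessenrodt, On multiplicity-free products of Schur $P$-functions, \emph{Ann. Comb.} \textbf{6} (2002), 119--124.

\bibitem{be18}
C.~Bessenrodt, Critical classes, Kronecker products of spin characters, and the Saxl conjecture, \emph{Algebr. Comb.} \textbf{1} (2018), 353--369.

\bibitem{bbs}
C.~Bessenrodt, C.~Bowman and L.~Sutton, Kronecker positivity and $2$-modular representation theory, \emph{Trans. Amer. Math. Soc. Ser.~B} \textbf{8} (2021), 1024--1055.

\bibitem{bk}
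C.~Bessenrodt and A.~Kleshchev, On Kronecker products of spin characters of the double covers of the symmetric groups, \emph{Pacific J. Math.} \textbf{198} (2001), 295--305.

\bibitem{cgo}
Y.~Chen, F.~Gu and W.~Osborne, Spin representations of finite Coxeter groups and generalisations of Saxl's conjecture, preprint, 2024.

\bibitem{dewitt}
E.~DeWitt, \emph{Identities relating Schur $s$-functions and $Q$-functions}, PhD thesis, University of Michigan, 2012.

\bibitem{fm}
M.~Fayers and E.~McDowell, Spin characters of the symmetric group which are proportional to linear characters in characteristic $2$, \emph{Ann. Represent. Theory} \textbf{2} (2025), 37--83.

\bibitem{hstz}
G.~Heide, J.~Saxl, P.~H.~Tiep and A.~Zalesski, Conjugacy action, induced representations and the Steinberg square for simple groups of Lie type, \emph{Proc. Lond. Math. Soc.} \textbf{106} (2013), 908--930.

\bibitem{hh}
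P.~Hoffman and J.~Humphreys, \emph{Projective representations of the symmetric groups}, Oxford University Press, 1992.

\bibitem{ik}
C.~Ikenmeyer, The Saxl conjecture and the dominance order, \emph{Discrete Math.} \textbf{338} (2015), 1970--1975.

\bibitem{james}
G.~James, \emph{The representation theory of the symmetric groups}, Lecture Notes in Mathematics 682, Springer, 1978.

\bibitem{ls}
S.~Luo and M.~Sellke, The Saxl conjecture for fourth powers via the semigroup property, \emph{J. Algebraic Combin.} \textbf{45} (2017), 33--80.

\bibitem{lu}
G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Annals of Mathematics Studies 107, Princeton University Press, 1984.

\bibitem{mac}
I.~Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press, 1995.

\bibitem{oai1}
OpenAI, A cyclic polytabloid proof of Saxl's conjecture, preprint, 2026, \url{https://github.com/openai/math}.

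\bibitem{oai2}
OpenAI, Universal tensor squares for symmetric groups, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{pp}
I.~Pak and G.~Panova, Durfee squares, symmetric partitions and bounds on Kronecker coefficients, arXiv:2207.02561.

\bibitem{ppv}
I.~Pak, G.~Panova and E.~Vallejo, Kronecker products, characters, partitions, and the tensor square conjectures, \emph{Adv. Math.} \textbf{288} (2016), 702--731.

\bibitem{sl1}
Z.~Slonim, Kronecker coefficients of large degree and Littlewood--Richardson inequalities, arXiv:2611.11593.

\bibitem{sl2}
Z.~Slonim, The Saxl conjecture, arXiv:2612.02906.

\bibitem{stem}
J.~Stembridge, Shifted tableaux and the projective representations of symmetric groups, \emph{Adv. Math.} \textbf{74} (1989), 87--134.

\bibitem{worley}
D.~Worley, \emph{A theory of shifted Young tableaux}, PhD thesis, MIT, 1984.

\end{thebibliography}

\end{document}
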